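# Circular distributions and Euler systems without towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Coleman's conjecture on strict circular distributions for functions defined only on a thin group of roots of unity, for instance those of squarefree order. We also compute the quotient of the group of all circular distributions by its torsion and cyclotomic parts. Both results follow from a structure theorem for Euler systems of units, valid for every number field and every prime, with no $\mathbb Z_p$-extension required. That theorem also gives the equivariant Tamagawa number conjecture at $s=0$ for all abelian extensions of imaginary quadratic fields, including the primes 2 and 3.

## 1. Results

### 1.1. Previous work

Put $R=\varprojlim_n\mathbb Z[\mathrm{Gal}(\mathbb Q(\mu_n)/\mathbb Q)]$. For a group $W$ of roots of unity, let $P(W)$ be the set of primes $\ell$ with $\mu_\ell\subset W$. A *distribution on $W$* is a Galois-equivariant map $f:W\setminus\{1\}\to\overline{\mathbb Q}^\times$ such that:

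* $\prod_{\xi\in\mu_\ell}f(\xi\zeta)=f(\zeta^\ell)$ whenever $\ell\in P(W)$ and $\zeta^\ell\ne1$;
* $f(\zeta)$ is a unit, except that it need only be an $\ell$-unit if $\zeta$ has $\ell$-power order.

It is *strict* if $f(\xi\zeta)\equiv f(\zeta)$ modulo the primes above $\ell$ whenever $\xi\in\mu_\ell\subset W$ and $\zeta\ne1$ has order prime to $\ell$. Examples are $\Phi(\zeta)=1-\zeta$ and the function $\delta_{\rm odd}$, which is $-1$ on elements of odd order and $1$ elsewhere.

For $W=\mu_\infty$ the unit condition is automatic, and we obtain Coleman's group $\mathcal F^{\rm d}$. Put $\mathcal F^{\rm c}=\Phi^R$ and $Q=\mathcal F^{\rm d}/\mathcal F^{\rm d}_{\rm tor}\mathcal F^{\rm c}$, and write $\tau$ for complex conjugation.

* Burns and Seo [BS, Thm. 1.2] embed $Q$ in $\widehat R(1+\tau)/R(1+\tau)$. They state Coleman's conjecture in a form that implies $Q=0$.
* The preprint [BDS] asserts that form of the conjecture. It deduces that every strict distribution on $\mu_\infty$ lies in $\langle\delta_{\rm odd}\rangle\mathcal F^{\rm c}$.
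* Bullach, Burns, Daoud and Seo [BBDS] prove their Scarcity Conjecture for Euler systems over $\mathbb Q$ and imaginary quadratic fields, after inverting 2 and the ramified primes and assuming that $\mu$-invariants vanish. They announce a supplementary article that proves Coleman's original conjecture and describes $\mathcal F^{\rm d}$, noting that many distributions are not cyclotomic.
* Over general number fields, [BDSS] constructs determinantal Euler systems and conjectures that they account for essentially all Euler systems. It proves partial results for odd $p$. Sakamoto [Sa] obtains freeness results assuming Greenberg's conjecture.
* Following Bley [Bl] and Bullach–Hofer [BH], Bullach and Burns [BB] prove the $p$-part of the equivariant Tamagawa number conjecture (eTNC) for abelian extensions of imaginary quadratic fields when $p>3$. They also have results over general fields, conditional on the Rubin–Stark conjecture.

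The classification results in [BS], [BDS] and [BBDS] use the values of a system along $\mathbb Z_p$-towers. We show that towers are unnecessary.

### 1.2. Statements

Call a set $P$ of primes of a number field $k$ *Frobenius-dense* if every conjugacy class in every finite Galois group over $k$ is the Frobenius class of infinitely many primes in $P$. Sets of density one are Frobenius-dense, and so are some sets of density zero.

**Theorem 1.** *If $P(W)$ is Frobenius-dense, every strict distribution on $W$ is the restriction of $\Phi^\lambda$ or of $\delta_{\rm odd}\Phi^\lambda$ for some $\lambda\in R$.*

Thus values at squarefree levels on a sparse set of primes already force cyclotomicity, with no prime inverted.

For $f\in\mathcal F^{\rm d}$, let $v_\ell(f)$ be the normalised valuation of $f(\zeta_\ell)$ at the prime of $\mathbb Q(\mu_\ell)$ above $\ell$. Put
$$V=\Big\{(v_\ell)\in\prod_\ell\mathbb Z:\ v_\ell\equiv v_p \bmod p^a\text{ for every prime power }p^a\mid \ell-1\Big\}.$$

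**Theorem 2.** *The map $f\mapsto(v_\ell(f))_\ell$ induces an isomorphism $Q\cong V/\mathbb Z$. This group is isomorphic to $\mathbb Z^{\mathbb N}$.*

Now fix a prime $p$ and a number field $k$ with $r$ archimedean places. Let $\mathcal K/k$ be an abelian extension in which these places split completely. Assume that $\mathcal K$ contains the ray class field $k(\mathfrak q)$ for all $\mathfrak q$ in a Frobenius-dense set $P$.

A *pair* $(F,S)$ consists of a finite extension $F$ of $k$ in $\mathcal K$ and a nonempty finite set $S$ of finite primes containing those ramified in $F$. Put $G_F=\mathrm{Gal}(F/k)$, $A_F=\mathbb Z_p[G_F]$ and $\mathbb A=\varprojlim A_F$. The symbol $G_k$ is reserved for the absolute Galois group.

A prime $\mathfrak t\notin S$ is *admissible* if $\mathfrak t\nmid p\,\#\mu(F)$. Let $U$ be the $p$-completion of the group of $S$-units of $F$ congruent to 1 at the primes above $\mathfrak t$. Put $\delta_{\mathfrak t}=1-\mathrm N\mathfrak t\cdot\mathrm{Fr}_{\mathfrak t}^{-1}$ and
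$$\mathfrak c_{\mathfrak t}(x)=\{\varphi(\delta_{\mathfrak t}x):\varphi\in\textstyle\bigwedge^r_{A_F}\mathrm{Hom}_{A_F}(U,A_F)\}.$$
An *Euler system* is a collection $c_{F,S}\in\mathbb Q_p\otimes\bigwedge^r_{\mathbb Z[G_F]}\mathcal O_{F,S}^\times$ with $\mathfrak c_{\mathfrak t}(c_{F,S})\subset A_F$ for all admissible $\mathfrak t$, and with
$$\mathrm N_{F'/F}\,c_{F',S'}=\prod_{v\in S'\setminus S}(1-\mathrm{Fr}_v^{-1})\,c_{F,S}\qquad(F\subset F',\ S\subset S').\tag{1}$$
Fix an isomorphism $\mathbb C\cong\mathbb C_p$. The Rubin–Stark elements $\varepsilon_{F,S}$ satisfy (1), and the Rubin–Stark conjecture [Ru1] predicts that they form an Euler system. This is known if $k$ is $\mathbb Q$ or imaginary quadratic ([Ta, IV.3.9], [Ru1, Prop. 2.5]).

Let $B_j\subset k^\times$ consist of the elements that generate the $p^j$-th power of an ideal, and put $E_j=k(\mu_{p^j},B_j^{1/p^j})$. These fields increase with $j$ and are unramified outside $p\infty$. A finite-order character is *exceptional* if it factors through some $\mathrm{Gal}(E_j/k)$. For $k=\mathbb Q$ this means that its conductor is a power of $p$. An Euler system $c$ is *negligible* if $e_\chi c_{F,S}=0$ for all pairs and all non-exceptional $\chi$.

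**Theorem 3.** *Let $z$ be the determinantal Euler system of §2.*

1. *For every Euler system $c$ there is a unique $\lambda\in\mathbb A$ such that $c-\lambda z$ is negligible.*
2. *If $\varepsilon$ is an Euler system, the same holds with $\varepsilon$ in place of $z$.*
3. *If $\mathcal K$ contains the cyclotomic $\mathbb Z_p$-extension, negligible systems vanish at every pair for which $S$ contains the primes above $p$.*

**Theorem 4.** *The eTNC for $(h^0(\mathrm{Spec}\,F),\mathbb Z[\mathrm{Gal}(F/k)])$ holds for every finite abelian extension $F$ of every imaginary quadratic field $k$.*

**What is new.** To my knowledge, Theorem 1 is new for $W\neq\mu_\infty$, Theorem 3 is new in this generality, and Theorem 4 is new at $p=2,3$. Theorem 2 shows that [BS, Conj. 1.1] and the main statement of [BDS] fail without strictness. It may overlap with the description announced in [BBDS], which I have not seen, and I claim no priority for it.

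**Method.** The denominators of the ratio $c/z$ are controlled by class groups, as in [BS, §6.3]. We patch tamely ramified extensions into power series rings. We then choose auxiliary primes so that the patched class group has support of codimension at least two, which leaves no room for poles.

Auxiliary primes go back to Thaine and Kolyvagin. Patching is due to Taylor and Wiles, and we use Scholze's ultrafilter form, which Sweeting [Sw] applied to Euler systems. The relevance of pseudo-nullity appears in [Sa], and "horizontal" arguments appear in [BBDS]. A condition like non-exceptionality occurs in [Ru2, §9.1].

## 2. Preliminaries

### 2.1. The determinantal system

We recall standard facts from [BKS, §§2–5] and [BDSS, §3]. All class groups are $p$-completed. Let $D_{F,S}$ be the module of degree-zero $\mathbb Z_p$-divisors on the primes of $F$ above $S$.

There is a perfect complex $C$ of $A_F$-modules, acyclic outside degrees 0 and 1, with $H^0(C)=U$ and $H^1(C)\cong A_F^r\oplus\mathcal X_{F,S,\mathfrak t}$. Here
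$$0\to \mathrm{Cl}_{S,\mathfrak t}(F)\to\mathcal X_{F,S,\mathfrak t}\to D_{F,S}\to0\tag{2}$$
is exact, and $\mathrm{Cl}_{S,\mathfrak t}(F)$ is the $S$-ray class group modulo $\mathfrak t$.

The regulator identifies $\det C$ with $u_F\,\theta^*_{F,S,\mathfrak t}(0)A_F$, where $\theta^*$ is the equivariant leading term and $u_F\in\mathbb C_p[G_F]^\times$. The $p$-part of the eTNC says that $u_F\in A_F^\times$.

The class of $u_F$ modulo $A_F^\times$ is independent of $S$ and $\mathfrak t$, and is functorial for quotients and subgroups of $G_F$ (see also [BF, §4]). By compactness we may choose the $u_F$ compatibly under projection. Restriction to the trivial subgroup and the class number formula give
$$\prod_{\chi\in\widehat{G_F}}\chi(u_F)\in\mathbb Z_p^\times.\tag{3}$$

Put $z_{F,S}=u_F\varepsilon_{F,S}$. The complex $C$ gives an exact sequence
$$0\to U\to A_F^{d+r}\to A_F^d\to\mathcal X_{F,S,\mathfrak t}\to0.$$
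The element $\delta_{\mathfrak t}z_{F,S}$ is the image of a basis of $\det C$. Up to a unit and signs, its coordinates in $\bigwedge^rA_F^{d+r}$ are the $d\times d$ minors of the middle map [BKS, Lem. 4.3, Thm. 5.14].

For any embedding of $U$ in a free module with $\mathbb Z_p$-free cokernel, functionals on $U$ extend. So $\mathfrak c_{\mathfrak t}(x)$ is generated by the coordinates of $\delta_{\mathfrak t}x$. Hence $z$ is an Euler system, and
$$\mathfrak c_{\mathfrak t}(z_{F,S})=\mathrm{Fit}_{A_F}(\mathcal X_{F,S,\mathfrak t}).\tag{4}$$
The description by coordinates also shows that $\mathfrak c_{\mathfrak t}(x)$ is unchanged when $S$ is enlarged, and that $\mathfrak c_{\mathfrak t}(\mathrm N_{F'/F}x)$ is the projection of $\mathfrak c_{\mathfrak t}(x)$.

### 2.2. The ratio

Fix an Euler system $c$, and fix decomposition groups $G_v\subset G_k$. For $\chi\ne1$, let $F_\chi$ be the field cut out by $\chi$. Choose a pair $(F_\chi,S)$ with $\chi(G_v)\ne1$ for all $v\in S$. The $\chi$-part of the exterior power is then a line spanned by $e_\chi z_{F_\chi,S}$. Define $\rho(\chi)$ by $e_\chi c=\rho(\chi)e_\chi z$ at this pair. By (1), the same equality holds at every pair whose field contains $F_\chi$.

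Put $\rho_F=\sum_{\chi\neq1}\rho(\chi)e_\chi\in\mathbb Q_p[G_F]$. These elements are compatible under projection, and (4) gives
$$(1-g)\,\mathrm{Fit}(\mathcal X_{F,S,\mathfrak t})\,\rho_F\subset A_F\qquad(g\in G_F).\tag{5}$$

### 2.3. Three standard facts

**(S)** Sah's lemma: if $g$ is central in a group $\Gamma$, then $g-1$ kills $H^1(\Gamma,M)$.

**(K)** Let $K$ be a number field with $w$ roots of unity. If $a\in K^\times$ is a $p^n$-th power in $K(\mu_{p^\infty})$, then $a^w$ is a $p^n$-th power in $K$. This follows from (S).

**(N)** A group is not the union of one proper subgroup and finitely many subgroups of infinite index [Ne].

## 3. Patched families

Fix a nonprincipal ultrafilter on the positive integers. Limits and "almost all $j$" refer to it. Put $\mathbf G=\prod_jG_k$ and $\mathbf E=\prod_j\mathrm{Gal}(\bar k/E_j)$.

### 3.1. Directions and families

Suppose that $\mathfrak q\nmid p$ splits completely in $E_j$. The kernel of
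$$(\mathcal O_k/\mathfrak q)^\times/p^j\to\mathrm{Gal}(k(\mathfrak q)/k)/p^j$$
comes from $B_j$, so it is trivial. Hence the $p^j$-th power residue symbol extends to a character $\mathrm{Gal}(k(\mathfrak q)/k)\to\mathbb Z/p^j$. This character cuts out a cyclic extension of degree $p^j$, totally ramified at $\mathfrak q$ and unramified elsewhere.

A *direction* $\mathbf q$ is a sequence of such primes $\mathfrak q_j\in P$, with such characters and with chosen Frobenius elements. It gives a limit character $\eta:\mathbf G\to\mathbb Z_p$, a Frobenius element $\phi\in\mathbf E$, and a decomposition group $\mathbf G_{\mathbf q}=\prod_j G_{\mathfrak q_j}$. By Frobenius density, we can make $\phi$ agree with any given $g\in\mathbf E$ on any given sequence of finite Galois extensions, while $\mathfrak q_j$ avoids any given finite set.

A *family* $\mathbf F=(F,S;\mathbf q_1,\dots,\mathbf q_s)$ consists of a pair and of directions whose $j$-th primes are distinct and lie outside $S$. We allow $S=\emptyset$ if $s\ge1$. The *places* of $\mathbf F$ are its directions and the primes of $S$, viewed as constant sequences.

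Let $F_j$ be the compositum of $F$ with the $s$ cyclic extensions of degree $p^j$. Let $S_j$ be $S$ together with the $s$ primes. Then $G_{F_j}=G_F\times(\mathbb Z/p^j)^s$. Put
$$\Lambda=\varprojlim A_{F_j}=A_F[[X_1,\dots,X_s]].$$
This ring is reduced and Cohen–Macaulay. Taking limits gives a surjective ring map $\prod_jA_{F_j}\to\Lambda$, and hence a homomorphism $\mathbf G\to\Lambda^\times$. A prime of $\Lambda$ is *non-exceptional* if it does not contain $1-g$ for some $g\in\mathbf E$.

### 3.2. A module described by cocycles

Let $M$ be a discrete torsion $A_F$-module. Let $\mathrm{Sel}_S(M)\subset H^1(k,M)$ consist of the classes that are unramified outside $S$ and trivial at $S$ and at infinity.

Let $\mathcal H_S(M)$ be the group of tuples $(y,(m_v)_{v\in S})$, where $y$ is a cocycle representing such a class and $y(g)=(g-1)m_v$ on $G_v$. Tuples are taken modulo those of the form $(g\mapsto(g-1)m,\ (m)_v)$.

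Normalising one $m_v$ to be zero shows that $\mathcal H_S$ is left exact. Put $\mathcal Y_{F,S}=\mathcal H_S(A_F^\vee)^\vee$, where $\vee$ denotes the Pontryagin dual. Left exactness gives
$$\mathcal H_S(M)=\mathrm{Hom}_{A_F}(\mathcal Y_{F,S},M)$$
for finite $M$. In particular $\mathcal Y_{F',S}\otimes_{A_{F'}} A_F=\mathcal Y_{F,S}$. Shapiro's lemma and class field theory give an exact sequence
$$0\to\mathrm{Cl}_S(F)\to\mathcal Y_{F,S}\to D_{F,S}\to0.\tag{6}$$
For $v\notin S$, the map $\mathcal H_{S\cup\{v\}}(M)\to\mathcal H_S(M)$ has kernel $H^0(k_v,M)$, and its cokernel embeds in $H^1_{\rm ur}(k_v,M)$. Both groups are killed by $1-\mathrm{Fr}_v^{-1}$.

For a family, write $\mathcal Y_j=\mathcal Y_{F_j,S_j}$ and $\mathcal X_j=\mathcal X_{F_j,S_j,\mathfrak t_j}$, with any admissible primes $\mathfrak t_j$.

**Lemma 5.** *The numbers of generators of $\mathcal X_j$ and $\mathcal Y_j$ are bounded by some $d$ independent of $j$.*

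*Proof.* The claim is clear for $D_{F_j,S_j}$. By (2), (6) and Nakayama's lemma, it suffices to bound $\mathrm{Hom}_{A_{F_j}}(\mathrm{Cl}_{S_j,\mathfrak t_j}(F_j),M)$ for simple $M$. Such an $M$ is one of the finitely many simple $A_F$-modules.

By inflation–restriction, it suffices to bound $H^2(G_{F_j},M)$ and the group of classes in $H^1(k,M)$ unramified outside $S_j\cup\{\mathfrak t_j\}$. The first is bounded by the Künneth formula. The second is bounded by class field theory for $F$, since $\#S_j$ is constant. ∎

Consequently the ideals $\lim\mathrm{Fit}(\mathcal Y_j)$ and $\lim\mathrm{Ann}(\mathcal Y_j)$ define the same closed set $Z(\mathbf F)\subset\mathrm{Spec}\,\Lambda$. Let $\Omega(\mathbf F)$ be the open set of non-exceptional primes outside $Z(\mathbf F)$.

### 3.3. The patched ratio

**Lemma 6.** *For $\mathfrak P\in\Omega(\mathbf F)$ there are $b_j\in A_{F_j}$ with $b_j\rho_{F_j}\in A_{F_j}$ and $\lim b_j\notin\mathfrak P$.*

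*Proof.* Choose $g\in\mathbf E$ with $1-g\notin\mathfrak P$, and $a_j\in\mathrm{Ann}(\mathcal Y_j)$ with $\lim a_j\notin\mathfrak P$. Choose admissible $\mathfrak t_j$ with Frobenius $g_j$ on $F_jE_j$. Then $\lim\delta_{\mathfrak t_j}=1-g^{-1}$.

The element $\delta_{\mathfrak t_j}$ kills the kernel of $\mathrm{Cl}_{S_j,\mathfrak t_j}\to\mathrm{Cl}_{S_j}$. By (2) and (6), $\delta_{\mathfrak t_j}a_j^2$ therefore kills $\mathcal X_j$. By (5), we may take $b_j=(1-g_j)(\delta_{\mathfrak t_j}a_j^2)^d$. ∎

The fractions $\lim(b_j\rho_{F_j})/\lim b_j$ agree on overlaps, by cross-multiplication. They define a regular function $\rho_{\mathbf F}$ on $\Omega(\mathbf F)$.

Suppose that $\mathbf F$ is obtained from $\mathbf F'$ by shrinking the pair and omitting some directions. Then $\mathrm{Spec}\,\Lambda$ is closed in $\mathrm{Spec}\,\Lambda'$. Let $e\in\Lambda$ be the product of the Euler factors $1-\phi_v^{-1}$ over the omitted places.

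**Lemma 7.** *The sets $\Omega(\mathbf F)$ and $\Omega(\mathbf F')$ have the same points in $\mathrm{Spec}\,\Lambda[1/e]$. On these points $\rho_{\mathbf F'}$ restricts to $\rho_{\mathbf F}$.*

*Proof.* By base change of Fitting ideals, $Z(\mathbf F')\cap\mathrm{Spec}\,\Lambda$ is defined by the modules $\mathcal Y_{F_j,S_j'}$. The maps $\mathcal Y_{F_j,S_j}\to\mathcal Y_{F_j,S'_j}$ have kernel and cokernel killed by the product of the omitted Euler factors. This proves the first claim. The second follows by projecting the elements $b_j$ for $\mathbf F'$. ∎

## 4. Forcing codimension two

Let $\mathcal O$ be the valuation ring of a nonarchimedean local field $K$, with uniformiser $\varpi$. A continuous ring map $\Psi:\Lambda\to\mathcal O$ is a *good point* of $\mathbf F$ if:

* $\Psi(\mathbf E)\ne1$;
* $\Psi(\mathbf G_v)\ne1$ for every place $v$ of $\mathbf F$;
* $K$ has characteristic zero, or $\Psi(\mathbf G)$ is infinite.

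Fix a good point with kernel $\mathfrak P$, and fix $g_0\in\mathbf E$ with $\Psi(g_0)\ne1$. Put $\mathbf N=\prod_j\mathrm{Gal}(\bar k/F_jE_j)$. Since $F_j/k$ is abelian, $g_0$ is central in $\mathbf G/\mathbf N$.

### 4.1. Selmer spaces

For fixed $n$ and large $j$, the map $\Psi$ makes $M_n=\mathcal O/\varpi^n$ an $A_{F_j}$-module. Let $H_n$ be the ultraproduct of the groups $\mathrm{Sel}_{S_j}(M_n)$. Let $H_n^*$ be the ultraproduct of the dual Selmer groups, defined by the orthogonal local conditions on $M_n^*=\mathrm{Hom}(M_n,\mu_{p^\infty})$. Both have length $O(n)$, by dévissage and the class field theory bound used in Lemma 5.

Taking limits of compatible representatives, we represent elements of $\varprojlim H_n$ by cocycles $\mathbf G\to\mathcal O(\Psi)$. Likewise, elements of $\varprojlim H_n^*$ are represented by cocycles $\mathbf G\to\mathcal O(\Psi^{-1}\chi_{\rm cyc})$. If a limit cocycle vanishes on a product $\prod_j\Gamma_j$ of subgroups, then for each $n$ its components vanish on $\Gamma_j$ for almost all $j$. So local conditions can be checked on the limit.

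Let $H$ and $H^*$ be the $K$-spans in $\mathrm{Hom}(\mathbf N,K)$ of the restrictions of these two kinds of cocycles. By (S), a cocycle that vanishes on $\mathbf N$ becomes a coboundary after multiplication by $\Psi(g_0)-1$. Put $h=\dim H$ and $t=h+1$.

**Lemma 8.** *We have $\dim H^*\ge t$. Every nonzero element of $H$ or $H^*$ has infinite image.*

*Proof.* Evaluation at $h$ suitable elements of $\mathbf N$ shows that $H_n$ has length at least $hn-O(1)$. The Greenberg–Wiles formula [NSW, (8.7.9)] reads
$$\frac{\#\mathrm{Sel}(M_n)}{\#\mathrm{Sel}(M_n^*)}=\frac{\#H^0(k,M_n)}{\#H^0(k,M_n^*)}\prod_v\frac{\#L_v}{\#H^0(k_v,M_n)},$$
where $L_v$ is the local condition. Each finite place contributes at most 1, and each archimedean place contributes $1/\#M_n$. Both global $H^0$ groups are killed by $\Psi(g_0)-1$. Hence $H_n^*$ has length at least $tn-O(1)$.

For $m\geq n$, the local conditions for $M_m$ surject onto those for $M_n$. Dually, the conditions for $M_n^*$ are the inverse images of those for $M_m^*$. Thus $H_n^*$ maps onto $(\varinjlim H_m^*)[\varpi^n]$ with bounded kernel. It follows that $\varinjlim H_m^*$ has corank at least $t$, so $\varprojlim H_n^*$ has rank at least $t$. By (S), $\dim H^*\ge t$.

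The last assertion is clear in characteristic zero. In characteristic $p$, the image is stable under $\Psi(\mathbf G)$ or under $(\Psi^{-1}\chi_{\rm cyc})(\mathbf G)$, and both groups are infinite. ∎

Consider new directions $\mathbf q_0,\dots,\mathbf q_t$, with characters $\eta_i$ and Frobenius elements $\phi_i$. Call them *suitable* if:

* **(a)** $\Psi(\phi_0)\ne1$;
* **(b)** $\phi_i\in\mathbf N$ and $\eta_0(\phi_i)\ne0$ in $K$, for $1\le i\le t$;
* **(c)** the evaluations at $\phi_1,\dots,\phi_t$ are linearly independent on $H^*$, and any $h$ of them are linearly independent on $H$.

**Lemma 9.** *Suitable directions exist.*

*Proof.* Choose $\mathbf q_0$ with Frobenius agreeing with $g_0$ on the fields $F_jE_j$. Its inertia group lies in $\mathbf N$, so $\eta_0(\mathbf N)=\mathbb Z_p$. Using (N) and Lemma 8, choose $g_1,\dots,g_t\in\mathbf N$ successively, so that $g_i$ avoids:

* the subgroup $\eta_0^{-1}(p\mathbb Z_p)$;
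* the kernel of some nonzero element of $H^*$ vanishing at $g_1,\dots,g_{i-1}$;
* if $i\le h$, the kernel of some nonzero element of $H$ vanishing at $g_1,\dots,g_{i-1}$;
* if $i=t$, the kernels of the members of the basis of $H$ dual to $g_1,\dots,g_h$.

All these homomorphisms factor through a sequence of finite Galois extensions. One may take the maximal abelian extension of $F_jE_j$ of exponent $p^j$ unramified outside $S_j$, $\mathfrak q_{0,j}$, $p$ and $\infty$. Choose $\phi_i$ to agree with $g_i$ on these fields. ∎

### 4.2. The key proposition

Adjoin suitable directions to $\mathbf F$ to obtain a family $\mathbf F'$. Write $\Lambda'=\Lambda[[X_0,\dots,X_t]]$, where the $X_i$ now denote the new variables, and put $\mathfrak P'=(\mathfrak P,X_0,\dots,X_t)$.

**Proposition 10.** *The set $Z(\mathbf F')$ has codimension at least two in $\mathrm{Spec}\,\Lambda'_{\mathfrak P'}$, and $\rho_{\mathbf F'}$ extends to an element $\lambda'\in\Lambda'_{\mathfrak P'}$. The image of $\lambda'$ in $\Lambda_{\mathfrak P}$ agrees with $\rho_{\mathbf F}$ at every minimal prime $\mathfrak p\subset\mathfrak P$ that lies in $\Omega(\mathbf F)$.*

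*Proof.* Write $\mathcal Y'_j=A_{F'_j}^d/\mathcal R_j$ and put $\mathcal Y_\infty=(\Lambda')^d/\lim\mathcal R_j$. Then $\mathrm{Fit}(\mathcal Y_\infty)\subset\lim\mathrm{Fit}(\mathcal Y'_j)$. For a finite $\Lambda'$-module $M$, the group $\mathrm{Hom}(\mathcal Y_\infty,M)$ is the ultraproduct of the groups $\mathcal H_{S'_j}(M)$, since both are the same subset of $M^d$.

*Step 1: first-order deformations.* For $a\in\mathcal O^{t+1}$ put $\eta_a=\sum_{i=0}^ta_i\eta_i$. Let $M_a=\mathcal O[T]/(T^2)$, with $\Lambda'$ acting through $\Psi$ and $X_i\mapsto a_iT$. Then $\mathbf G$ acts on $M_a$ by $\Psi\cdot(1+T\eta_a)$.

Let $\mathcal L$ be the union of the linear spaces
$$\{a_i=a_{i'}=0\}\quad(1\le i<i'\le t),\qquad\{a_i=\eta_a(\phi_i)=0\}\quad(1\le i\le t).$$
By (b), each has codimension two. We claim that *for $a\notin\mathcal L$, every homomorphism $\mathcal Y_\infty\to M_a$ is zero modulo $T$.*

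Such a homomorphism gives a limit tuple $(\tilde y,(\tilde m_v))$. Let $(y_0,(m_v))$ be its reduction modulo $T$. The cocycle $y_0$ is locally a coboundary at the new directions. So it defines an element of $H$ vanishing at $\phi_1,\dots,\phi_t$, and this element is zero by (c). After multiplying by $\Psi(g_0)-1$ and subtracting a trivial tuple, we may assume $y_0=0$. Thus $\tilde y=Ty$, where $y$ is a limit cocycle with values in $\mathcal O(\Psi)$.

Each $m_v$ is now fixed by $\mathbf G_v$. Hence $m_v=0$ at the places of $\mathbf F$ and at $\mathbf q_0$, and $y$ is locally a coboundary at these places. For $1\le i\le t$ we have
$$y=m_i\eta_a\quad\text{on }\mathbf G_{\mathbf q_i}.\tag{7}$$

Pair $y$ with $x\in\varprojlim H_n^*$. Only $\mathbf q_1,\dots,\mathbf q_t$ contribute to the sum of local invariants. At these places both modules are trivial and $x$ is unramified. Global reciprocity, applied for each $n$ and almost all $j$, gives
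$$\sum_{i=1}^t x(\phi_i)\,y(\iota_i)=0,$$
where $\iota_i$ is a suitable generator of tame inertia at $\mathbf q_i$. By (c), every $y(\iota_i)$ is zero. Therefore $y$ defines an element of $H$, and (7) gives $m_ia_i=0$ for all $i$.

At most one of $a_1,\dots,a_t$ vanishes. If none does, all the $m_i$ vanish. Suppose $a_i=0$. Then $m_{i'}=0$ and $y(\phi_{i'})=0$ for the other $h$ indices $i'$, so $y|_{\mathbf N}=0$ by (c). Now (7) gives $m_i\eta_a(\phi_i)=0$, and so $m_i=0$. This proves the claim.

The claim also holds over finite extensions of $K$, because $H$ and $H^*$ commute with such extensions of scalars.

*Step 2: codimension.* Take a minimal presentation matrix of $\mathcal Y_\infty\otimes_{\Lambda'}K[[X_0,\dots,X_t]]$, with $m$ generators. Its entries have no constant term. Let $\Theta(X)$ be its linear part.

If $\Theta(a)$ had rank less than $m$, then after clearing denominators we would obtain a homomorphism to $M_a$ that is nonzero modulo $T$. By Step 1 and homogeneity, $\Theta(a)$ has rank $m$ for all $a\in\overline K^{\,t+1}\setminus\mathcal L$. So its $m\times m$ minors have no nonconstant common factor.

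The nonzero minors are initial forms of elements of the Fitting ideal. If that ideal lay in a proper principal ideal, the initial form of a generator would divide them all. Hence the Fitting ideal has height at least two in $K[[X_0,\dots,X_t]]$.

The map $\Lambda'_{\mathfrak P'}/\mathfrak P\Lambda'_{\mathfrak P'}\to K[[X_0,\dots,X_t]]$ is a flat local map of regular rings of dimension $t+1$. Therefore
$$\dim\Lambda'_{\mathfrak P'}/\mathrm{Fit}(\mathcal Y_\infty)\le\dim\Lambda_{\mathfrak P}+t-1=\dim\Lambda'_{\mathfrak P'}-2.$$
The ring $\Lambda'_{\mathfrak P'}$ is Cohen–Macaulay, and all its primes are non-exceptional. So $\rho_{\mathbf F'}$ extends across $Z(\mathbf F')$ to an element $\lambda'$.

*Step 3: specialisation.* Let $\mathbf F''$ be $\mathbf F$ with only $\mathbf q_0$ adjoined, so that $\Lambda''=\Lambda[[X_0]]$. By (a) and Lemma 7, the prime $(\mathfrak p,X_0)$ lies in $\Omega(\mathbf F'')$. Hence so does $\mathfrak p\Lambda''$.

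By (b), the Euler factors $1-(1+X_0)^{-\eta_0(\phi_i)}$ are not in $\mathfrak p\Lambda''$. By Lemma 7, $\lambda'$ and $\rho_{\mathbf F''}$ agree at $\mathfrak p\Lambda''$. Both give elements of the discrete valuation ring $\Lambda''_{(\mathfrak p,X_0)}$, so they agree in that ring. Setting $X_0=0$ and using Lemma 7 again finishes the proof. ∎

## 5. Proof of Theorem 3

**Proposition 11.** *For every $F$ there is $\lambda_F\in A_F$ with $\chi(\lambda_F)=\rho(\chi)$ for all non-exceptional characters $\chi$ of $G_F$.*

*Proof.* Throughout, $\chi$ runs over these characters. Choose a pair $(F,S)$ such that each set $S_\chi=\{v\in S:\chi(G_v)\ne1\}$ is nonempty.

*Choice of a direction.* The character $\chi$ is a good point of the family $(F_\chi,S_\chi)$ with no directions. By (6) it lies in $\Omega$, and the patched ratio there is $\rho(\chi)$. Finiteness of the class group gives $H=0$, so $t=1$. Choose a nonzero $x_\chi\in H^*$. Also choose a direction $\mathbf q_\chi$ satisfying (a), with character $\eta_\chi$.

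Let $h_k$ be the class number of $k$. For $v\in S$ write $v^{h_k}=(\alpha_v)$. The Kummer characters of the roots $\alpha_v^{1/p^j}$ have a limit
$$\kappa_v:\mathbf N_F=\prod_j\mathrm{Gal}(\bar k/FE_j)\to\mathbb Z_p(1).$$
We check that $\kappa_v\neq0$. Put $k'=k(\mu_{p^\infty},(\mathcal O_k^\times)^{1/p^\infty})$. If $\alpha_v^{1/p^n}\in k'$, then Kummer theory and (K) give $\alpha_v^w\in\mathcal O_k^\times k^{\times p^n}$, which is false for large $n$. So the Kummer character of $\alpha_v$ is nonzero over $k'$. Since $B_j^{h_k}\subset\mathcal O_k^\times k^{\times p^j}$, the extension $\bigcup_jFE_j$ of $k'$ has finite exponent. Hence $\kappa_v\ne0$.

The maps $x_\chi$ and $\eta_\chi$ are also nonzero on $\mathbf N_F$, since $\mathbf E/\mathbf N_F$ has finite exponent. By (N), there is a direction $\mathbf q$ whose Frobenius lies in $\mathbf N_F$ and outside the kernels of all the $x_\chi$, $\eta_\chi$ and $\kappa_v$.

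Then $(\mathbf q_\chi,\mathbf q)$ is suitable for each $\chi$. The character $\eta$ of $\mathbf q$ extends the power residue symbol, so also
$$\eta(\mathrm{Fr}_v)\ne0\qquad(v\in S).\tag{8}$$

Put $\mathbf F=(F,S;\mathbf q)$ and $\Lambda=A_F[[X]]$. Let $\mathfrak p_\chi$ be the minimal prime belonging to $\chi$. By (8), no Euler factor at a prime of $S$ lies in $\mathfrak p_\chi$. So Lemma 7 allows us to shrink the pair freely when working at $\mathfrak p_\chi$.

*The point $X=0$.* Apply Proposition 10 with $\mathbf F'=(F_\chi,S_\chi;\mathbf q_\chi,\mathbf q)$. The local ring has dimension two, so every prime other than the maximal ideal lies in $\Omega(\mathbf F')$. The extended ratio has value $\rho(\chi)$ at the maximal ideal.

Now omit $\mathbf q_\chi$, whose Euler factor is a unit in this ring. Lemma 7 shows that $\mathfrak p_\chi\in\Omega(\mathbf F)$. It also shows that the value $\rho_\chi\in\mathrm{Frac}\,\mathbb Z_p[\chi][[X]]$ of $\rho_{\mathbf F}$ at $\mathfrak p_\chi$ is regular at $X=0$, with $\rho_\chi(0)=\rho(\chi)$.

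*The other points.* Let $A^\circ$ be the image of $A_F$ in $\prod_\chi\mathbb Z_p[\chi]$. The $\rho_\chi$ define an element $\rho^\circ$ of the total fraction ring of $A^\circ[[X]]$. We show that it is regular at every height-one prime $\mathfrak P$ of this ring. The primes containing $X$ have just been treated.

Suppose that $X\notin\mathfrak P$, and let $\Psi$ be a map to the valuation ring of a local field with kernel $\mathfrak P$. Then $\Psi$ is nontrivial on the inertia group at $\mathbf q$, which lies in $\mathbf E$.

If $p\notin\mathfrak P$, then $\mathfrak P$ contains a unique minimal prime $\mathfrak p_\chi$. The point $\Psi$ is good for the family
$$(F_\chi,\{v\in S:\Psi(\mathbf G_v)\ne1\};\mathbf q),$$
and Proposition 10 gives regularity.

If $p\in\mathfrak P$, the quotient by $\mathfrak P$ is $\mathbb F[[X]]$ for a finite field $\mathbb F$. By (8), each $\Psi(\mathbf G_v)$ is infinite. So $\Psi$ is good for $\mathbf F$ itself, and Proposition 10 again gives regularity.

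The ring $A^\circ[[X]]$ is finite and free over $\mathbb Z_p[[X]]$, hence Cohen–Macaulay. Therefore $\rho^\circ\in A^\circ[[X]]$. Any lift of its constant term to $A_F$ serves as $\lambda_F$. ∎

**Lemma 12.** *Let $L/k$ be cyclic of degree $p^j$ and totally ramified at a prime $\mathfrak q\nmid p$ that is unramified in $F$. If every non-exceptional character kills $b\in A_{FL}$, then $b$ projects into $p^jA_F$.*

*Proof.* A character that is nontrivial on $\mathrm{Gal}(FL/F)$ is ramified at $\mathfrak q$, hence non-exceptional. So $b$ is invariant under this group, and is a multiple of its norm element. ∎

**Part 1.** The possible $\lambda_F$ in Proposition 11 form an inverse system of nonempty compact sets. An element $\lambda$ of the limit makes $c-\lambda z$ negligible. The difference of two such elements is killed by all non-exceptional characters. Lemma 12, with $j\to\infty$, shows that it is zero.

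**Part 2.** Take $c=\varepsilon$, so that $\chi(\lambda)=\chi(u)^{-1}$ for non-exceptional $\chi$. It suffices to show that $\lambda$ is a unit.

Given $F$, take $L\subset\mathcal K$ of degree $p$ as in Lemma 12. Dividing (3) for $FL$ by (3) for $F$ shows that $\prod_\psi\psi(\lambda)$ is a unit, where $\psi$ runs over the characters of $G_{FL}$ that do not factor through $G_F$. Each factor is integral, so each is a unit. Every character of $G_F$ is congruent to such a $\psi$ modulo the maximal ideal. Hence $\lambda_F\in A_F^\times$.

**Part 3.** Let $c$ be negligible, and let $S$ contain the primes above $p$. Let $F^{(n)}$ be the layers of the cyclotomic $\mathbb Z_p$-extension $F^{(\infty)}/F$. Choose $\mathfrak t$ above a large rational prime, and put
$$I=\varprojlim_n\mathfrak c_{\mathfrak t}(c_{F^{(n)},S})\subset\mathbb Z_p[[\mathrm{Gal}(F^{(\infty)}/k)]].$$
The transition maps are surjective, by (1) and §2.1.

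For any $j$, choose $\mathfrak q$ of large residue characteristic and $L$ of degree $p^j$ as in §3.1. Apply Lemma 12 to the elements of $\mathfrak c_{\mathfrak t}(c_{F^{(n)}L,S\cup\{\mathfrak q\}})$. Together with (1), this gives $(1-\mathrm{Fr}_{\mathfrak q}^{-1})I\equiv0\bmod p^j$. The element $\mathrm{Fr}_{\mathfrak q}$ has order divisible by $p^\infty$, so this Euler factor is not a zero divisor modulo $p^j$. Hence $I=0$, and $c_{F,S}=0$. ∎

## 6. Proof of Theorem 4

Let $k$ be imaginary quadratic, let $\mathcal K=k^{\rm ab}$, and let $p$ be any prime. Since $\varepsilon$ is an Euler system, §5 gives $\lambda\in\mathbb A^\times$ with $\chi(\lambda u)=1$ for all non-exceptional $\chi$.

We claim that every exceptional character factors through $\mathrm{Gal}(\mathbb Q^{\rm ab}/k)$. The field $E_j$ is Galois over $\mathbb Q$. It is generated by elements $\beta$ with $\beta^{p^j}\in k$ and $(\beta^{p^j})=\mathfrak a^{p^j}$ for an ideal $\mathfrak a$. Under every complex embedding, $|\beta|^2=\mathrm N\mathfrak a$. So every complex conjugation sends $\beta$ to $\mathrm N\mathfrak a/\beta$, and $\tau$ is central. Thus
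$$\mathrm{Gal}(E_j/\mathbb Q)=\mathrm{Gal}(E_j/k)\times\langle\tau\rangle,$$
which proves the claim.

The eTNC at $s=0$ holds for abelian extensions of $\mathbb Q$, by Burns–Greither [BG] for odd $p$ and Flach [Fl] for $p=2$. By functoriality, $u_F\in A_F^\times$ whenever $k\subset F\subset\mathbb Q^{\rm ab}$.

Hence $\lambda u-1$ projects to an element of $\mathbb Z_p[[\mathrm{Gal}(\mathbb Q^{\rm ab}/k)]]$ that is killed by all non-exceptional characters. Apply Lemma 12 with $L=kL_0$, where $L_0/\mathbb Q$ is cyclic of degree $p^j$ and of large prime conductor. It shows that this projection is zero.

So $\chi(\lambda u)=1$ for the exceptional characters as well. Therefore $u=\lambda^{-1}\in\mathbb A^\times$. ∎

## 7. Circular distributions

Fix roots of unity with $\zeta_{mn}^m=\zeta_n$, and write $f(n)=f(\zeta_n)$. All levels $n$ below satisfy $n>1$ and $\mu_n\subset W$. The distribution relations say that the norm of $f(n\ell)$ to $\mathbb Q(\mu_n)$ is $f(n)$ if $\ell\mid n$, and is $f(n)^{1-\mathrm{Fr}_\ell^{-1}}$ otherwise.

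We use two facts from [BS, Thm. 4.1]:

* A distribution on $\mu_\infty$ with values in roots of unity lies in $\mathcal F^{\rm d}_{\rm tor}\mathcal F^{\rm c}$.
* The action of $R$ on $\mu_\infty$ gives a surjection $R\to\widehat{\mathbb Z}$. Since $\Phi^{1-\tau}(\zeta)=-\zeta$, each function $\zeta\mapsto(-\zeta)^b$ with $b\in\widehat{\mathbb Z}$ therefore lies in $\mathcal F^{\rm c}$.

### 7.1. The associated Euler system

Take $k=\mathbb Q$ and $\mathcal K=\mathbb Q(W)^+$. For a pair $(F,S)$, choose a level $n$ with $F\subset\mathbb Q(\mu_n)$ whose prime factors lie in $S$, and put
$$c^f_{F,S}=\prod_{\ell\in S,\ \ell\nmid n}(1-\mathrm{Fr}_\ell^{-1})\cdot\Big(\tfrac12\otimes\mathrm N_{\mathbb Q(\mu_n)/F}f(n)\Big).$$
If no such level exists, then $F=\mathbb Q$ and we put $c^f_{F,S}=0$. These elements are well defined and satisfy (1).

They are integral, even for $p=2$. Indeed, $f(n)^{1-\tau}$ is a root of unity, and $\delta_{\mathfrak t}$ kills its $p$-part. So after $p$-completion $f(n)^{\delta_{\mathfrak t}}$ is real, and it is congruent to 1 above $\mathfrak t$. For $n>2$, its norm from $\mathbb Q(\mu_n)^+$ to $F$ accounts for the factor $\frac12$. For $n=2$, use $f(2)^{(\mathrm N\mathfrak t-1)/2}\equiv\pm1\bmod\mathfrak t$.

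The system $c^\Phi$ agrees with $\varepsilon$ at all nontrivial characters [Ta, III.5]. So for every $p$, Theorem 3 gives $\lambda_p\in\mathbb A$ such that $c^f-\lambda_pc^\Phi$ is negligible.

A surjection of profinite groups has a continuous section. Hence elements of $\varprojlim\mathbb Z[G_F]$ lift to $R$, and similarly with $\mathbb Z_p$-coefficients. Lift $\lambda_p$ and put $d_p=f\Phi^{-\lambda_p}$. This is a distribution with values in the $p$-completed unit or $\ell$-unit groups. These groups have no odd part modulo torsion, so $e_\chi d_p(n)=0$ unless $\chi$ is even and has $p$-power conductor.

**Lemma 13.** *If $d_p(n)$ is torsion for all $p$ and $n$, then $f\Phi^{-\lambda}$ takes values in roots of unity for some $\lambda\in R$.*

*Proof.* For each even character $\chi$ there is a level $n$ with $e_\chi\Phi(n)\ne0$: its conductor, or any prime level if $\chi=1$. By hypothesis, $\chi(\lambda_p)$ is the ratio of $e_\chi f(n)$ to $e_\chi\Phi(n)$. This ratio is algebraic, independent of $p$, and Galois-equivariant in $\chi$.

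So all the $\lambda_p$ equal a single element of $\varprojlim\mathbb Q[G_F]$. Its coefficients are $p$-integral for all $p$, hence integers. Lift it to $R$. ∎

### 7.2. Proof of Theorem 1

Let $f$ be strict, and fix $p$ and $n$. Let $\ell\in P(W)$ satisfy $\ell\equiv1\bmod np^j$, with $j\ge1$.

Characters ramified at $\ell$ kill $d_p(n\ell)$. So do the other characters, because its norm to $\mathbb Q(\mu_n)$ is trivial. Hence $d_p(n\ell)$ is torsion, and $d_p(n\ell)^{2n}=1$. By strictness, $d_p(n)^{2n}$ is a $p^j$-th power modulo every prime above $\ell$.

By Frobenius density, the class of $d_p(n)^{2n}$ modulo $p^j$-th powers becomes trivial in $\mathbb Q(\mu_{np^j})$. Applying (K) for all $j$ shows that $d_p(n)$ is torsion. By Lemma 13, we may now assume that $f$ takes values in roots of unity.

Let $f_p$ be the $p$-primary component of $f$, and let $\ell\ne p$. If $\ell^2$ divides the order of $\zeta$, equivariance and the distribution relation give $f_p(\zeta^\ell)=f_p(\zeta)^\ell$. Reduction above $\ell$ is injective on $p$-power roots of unity. Combining these facts with strictness and equivariance gives
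$$f_p(\omega\zeta)=f_p(\zeta)$$
whenever $\omega\in W$ has $\ell$-power order and $\zeta\ne1$ has order prime to $\ell$.

On elements of order prime to $p$, the function $f_p$ is trivial if $p$ is odd, and is therefore a constant sign if $p=2$. On all other elements it depends only on the $p$-primary component.

For $\zeta$ of order $p^a$, write $f_p(\zeta)=\zeta^{b_a}$ if $p$ is odd, and $f_2(\zeta)=(-\zeta)^{b_a}$ if $p=2$ and $a\ge2$. The distribution relation gives $b_{a+1}\equiv b_a\bmod p^a$. If $-1\in W$, then for $\omega$ of odd prime order,
$$f_2(-1)=f_2(-\omega)=f_2(\omega^2)/f_2(\omega)=1.$$
Thus, up to a factor $\delta_{\rm odd}$, we have $f(\zeta)=(-\zeta)^b$ for some $b\in\widehat{\mathbb Z}$. This function is the restriction of an element of $\mathcal F^{\rm c}$. ∎

### 7.3. Proof of Theorem 2

Let $W=\mu_\infty$ and write $v_\ell=v_\ell(f)$. The valuation of $f(\ell^a)$ is $v_\ell$ for all $a$.

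By Theorem 3(3), $d_p(n)$ is torsion whenever $p\mid n$. Hence $\lambda_p$ has augmentation $v_p$, and every nontrivial character kills every $d_p(n)$. In particular, $d_p(n)$ is torsion unless $n$ is a prime power. The element $d_p(\ell^a)$ has valuation $v_\ell-v_p$, and is torsion if this valuation is zero.

*The image lies in $V$.* Let $\ell\ne p$, and let $q\nmid2p\ell$ be prime. Then $d_p(q\ell)=\pm1$, so its norm $d_p(\ell)^{1-\mathrm{Fr}_q^{-1}}$ is trivial. As $q$ varies, this shows that $d_p(\ell)$ is Galois-invariant. So its valuation $v_\ell-v_p$ lies in $(\ell-1)\mathbb Z_p$, as required.

*The kernel.* Elements of $\mathcal F^{\rm d}_{\rm tor}\mathcal F^{\rm c}$ have constant $(v_\ell)$. Conversely, if $(v_\ell)$ is constant, every $d_p(n)$ is torsion. Lemma 13 and [BS, Thm. 4.1] then give $f\in\mathcal F^{\rm d}_{\rm tor}\mathcal F^{\rm c}$.

*Surjectivity.* Regard $v\in V$ as an element of $\prod_p\mathbb Z_p=\widehat{\mathbb Z}$. Then $v\equiv v_\ell\bmod\varphi(\ell^a)$ for every prime power $\ell^a$.

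Let $\nu_n$ be the sum of the elements of $\mathrm{Gal}(\mathbb Q(\mu_n)/\mathbb Q)$. We construct elements $s_n$ of the integral group rings such that:

* $s_m$ projects to $s_n$ modulo $\mathbb Z\nu_n$ whenever $n\mid m$;
* $\deg s_n\equiv v\bmod\varphi(n)$.

It suffices to do this along the sequence of factorials and then project. Given $s_n$ and the next factorial $m$, add a multiple of $\nu_n$ to make the degree congruent to $v$ modulo $\varphi(m)$, and let $s_m$ be any lift.

For prime powers $n=\ell^a$, adjust $s_n$ by a multiple of $\nu_n$ so that $\deg s_n=v_\ell$. These elements are then exactly compatible along each tower $(\ell^a)_a$.

Put $f(n)=\Phi(n)^{s_n}$. We have $\Phi(n)^{\nu_n}=1$ when $n$ is not a prime power, and $(1-\mathrm{Fr}_\ell^{-1})\nu_n=0$ when $\ell\nmid n$. So $f$ satisfies all the distribution relations, and $v_\ell(f)=v_\ell$.

*The structure of $V/\mathbb Z$.* Identify this group with $\{v\in V:v_2=0\}$. By the Chinese remainder theorem, the condition on $v_\ell$ reads $v_\ell\equiv L_\ell(v)\bmod(\ell-1)$, where $L_\ell$ is an integral linear form in the $v_p$ with $p<\ell$. The coordinates $(v_\ell-L_\ell(v))/(\ell-1)$, for odd $\ell$, give an isomorphism with $\mathbb Z^{\mathbb N}$. ∎
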